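\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ind}{ind}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[Navier--Stokes equations with an undamped inertial range]
{Stationary states for the two-dimensional Navier--Stokes equations with an undamped inertial range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the randomly forced two-dimensional Navier--Stokes equations when the damping is switched off on finitely many Fourier modes. A stationary state can then exist only if the nonlinearity carries away everything that is injected into these modes. Using two kinds of compensating functions, we prove that there is a unique stationary measure whenever every nonzero undamped steady Euler flow is linearly unstable. We verify this condition in almost every rectangle, for an arbitrary finite set of undamped modes above a fixed wave number. This gives stationary states with a direct enstrophy flux and an inverse energy flux across undamped ranges of any length. We also treat arbitrarily large sets of undamped modes on flat tori.
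\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the vorticity equation with partial damping and additive noise:
\begin{equation}\label{sys}
d\om+B(\om,\om)\,dt+D\om\,dt=\sigma\,dW,\qquad
B(f,g):=\nabla^\perp\Delta^{-1}f\cdot\nabla g.
\end{equation}
The domain is either a flat two-dimensional torus, on which $\om$ has mean zero, or a rectangle $(0,\pi l_1)\times(0,\pi l_2)$ with the free-slip condition $\om=\Delta^{-1}\om=0$ on the boundary. Functions on the rectangle are identified with functions on the doubled torus that are odd in each variable.

Let $H$ be the corresponding real $L^2$ space. It has an orthonormal basis $\{e_j\}$ with $-\Delta e_j=\la_je_j$, $0<\la_1\le\la_2\le\cdots$, consisting of multiples of $\cos k\cdot x$ and $\sin k\cdot x$ on the torus, and of $\sin(mx_1/l_1)\sin(nx_2/l_2)$ in the rectangle. We put $De_j=d_je_j$ and $\sigma W=\sum_j\sigma_jW_je_j$, where the $W_j$ are independent Brownian motions. Our standing assumption is the following.

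\medskip
\noindent{\bf Condition (A):}\ \
$d_j\ge0$ for all $j$, and there is $\nu>0$ such that $d_j=\nu\la_j$ for all but finitely many $j$. Moreover $\sigma_j\ne0$ for all $j$, and $\sum_j\la_j^2\sigma_j^2<\infty$.
\medskip

Since $D+\nu\Delta$ has finite rank, the usual well-posedness theory \cite{KS} applies. Equation \eqref{sys} defines a Feller process on $H$ with paths in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);H^1)$, and
\begin{equation}\label{ens}
d\|\om\|^2+2\ip{D\om}{\om}\,dt=\sum_j\sigma_j^2\,dt+2\ip{\om}{\sigma\,dW}.
\end{equation}
If $\Ker D=\{0\}$, this identity yields a stationary measure at once. Otherwise it gives no bound on the undamped modes that is uniform in time, and one has to show that the nonlinearity drains them.

This is the situation in Kraichnan's picture of two-dimensional turbulence \cite{Kr}. There friction acts on the largest scales, viscosity acts on the smallest, and nothing is dissipated in the inertial ranges between them. Our problem is whether a stationary state exists when the damping vanishes on such a range.

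Let us recall what is known. Elgindi, Hu and \v Sver\'ak \cite{EHS} studied the unforced equation with partial damping, and classified the Euler flows with finitely many modes. Bedrossian and Liss \cite{BL} took up the existence problem for stationary measures as a test of nonlinear energy transfer. They solved it for several finite-dimensional models with small kernels, among them a Galerkin truncation of \eqref{sys} in which two shear frequencies are undamped. Bedrossian, Blumenthal, Callis and Liss \cite{BBCL} allowed kernels of dimension less than $2d/3$ in $\R^d$, for a \emph{generic} nonlinearity of Euler type. For the equation with ordinary viscosity and large-scale damping, flux laws were derived in \cite{BCPW} under hypotheses of weak anomalous dissipation. To our knowledge, existence has not been proved for the Navier--Stokes nonlinearity with an undamped range of scales, even after truncation. We prove the following.

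\begin{thm}[Undamped inertial range]\label{main}
Let the domain be a rectangle with $l_1^2/l_2^2$ irrational. There is $\Lambda_0=\Lambda_0(l_1,l_2)$ with the following property. If the condition {\rm(A)} holds and $d_j>0$ whenever $\la_j\le\Lambda_0$, then \eqref{sys} has exactly one stationary probability measure. Under this measure $\|\om\|$ has finite moments of all orders.
\end{thm}

The threshold $\Lambda_0$ does not depend on the viscosity, the noise, or the number of undamped modes. Corollary \ref{flux} identifies the fluxes in this state, and shows why damping of the largest scales cannot be omitted in general.

Our method is related to the work of Ueda, Duan and Kawashima \cite{UDK} on hyperbolic systems with non-symmetric relaxation. They correct a degenerate energy identity in two ways: by cross terms that pass the dissipation along the coupling, as in \cite{SK,BZ}, and by an additional symmetric matrix $S$ that supplies what is still missing. We adapt the first correction, with the amplitude of the solution in place of the frequency, and use a matrix that resembles the second. The cross terms show that a large solution which dissipates little must stay near an undamped steady Euler flow. At such a flow they vanish. There we add a finite symmetric matrix $S$ to the enstrophy estimate for the \emph{difference} of two solutions, and conclude that the noise does not let the solution stay. The reduction to dissipation over short time intervals, and the use of instability to leave the kernel, are due to \cite{BL} in finite dimensions.

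The paper is organized in the following way. Section 2 contains the structural conditions and the general theorem. Section 3 proves the dissipation estimate on which it rests. Section 4 reduces the structural conditions to linear instability. In Section 5 we show that all but finitely many cellular flows in a rectangle are unstable, which gives Theorem \ref{main}. Section 6 deals with tori.

\medskip
\noindent{\bf Notations.}\ \
We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the inner product and norm of $H$, and $\|f\|_1=\|\nabla f\|$. With $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$ we have $B(f,g)=\{\Delta^{-1}f,g\}$. A \emph{finite matrix} is an operator on $H$ with finitely many nonzero entries in the basis $\{e_j\}$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Dissipative structure}

Let $P$ be the orthogonal projection onto $H_0:=\Ker D$, and let $Q=I-P$. By the condition (A), $H_0$ is finite-dimensional and
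\begin{equation}\label{coer}
\ip{Df}{f}\ge c\|Qf\|_1^2,\qquad \ip{Df}{f}\ge\nu\|f\|_1^2-C\|f\|^2.
\end{equation}
The undamped steady Euler flows and their linearized operators are
\[
M:=\{U\in H_0\,;\ B(U,U)=0\},\qquad L_Uf:=-B(U,f)-B(f,U).
\]
Define polynomial maps on $H_0$ by
\[
F(v)=-PB(v,v),\qquad f_0(v)=-QB(v,v),\qquad f_{j+1}(v)=f_j'(v)F(v).
\]
The first condition is a nonlinear form of the Kalman rank condition.

\medskip
\noindent{\bf Condition (R):}\ \
There is an integer $r$ such that $M$ is the set of common zeros of $f_0,\dots,f_r$.

\medskip
\noindent{\bf Condition (S):}\ \
For each $U\in M\setminus\{0\}$ there are $a,c_0>0$ and a finite real symmetric matrix $S$, with an eigenvalue greater than $1$, such that
\begin{equation}\label{S}
\ip{(S-I)f}{(L_U-a)f}\ge c_0\|f\|^2\qquad\text{for } f\in H\cap H^1.
\end{equation}

\noindent{\bf Condition (I):}\ \
For each $U\in M\setminus\{0\}$, the operator $L_U$ on the complexification of $H$ has an eigenvalue with positive real part.
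\medskip

\begin{thm}[Stationary measure]\label{thm1}
Assume the conditions {\rm(A)}, {\rm(R)} and {\rm(S)}. Then \eqref{sys} has exactly one stationary probability measure, and $\|\om\|$ has finite moments of all orders under it.
\end{thm}

\begin{remark}\label{rem}
We show in Section 4 that {\rm(R)} always holds and that {\rm(I)} implies {\rm(S)}. Hence Theorem \ref{thm1} is valid under the conditions {\rm(A)} and {\rm(I)}.
\end{remark}

The theorem follows from an estimate for large data on short time intervals.

\begin{thm}[Dissipation estimate]\label{thm2}
Assume {\rm(A)}, {\rm(R)} and {\rm(S)}. There are $R_0,p_0>0$ such that, for every initial datum with $R:=\|\om(0)\|\ge R_0$, the inequality
\begin{equation}\label{diss}
\int_0^{(\log R)^2/R}{\bf 1}_{\{\|\om\|\ge R/2\}}\ip{D\om}{\om}\,dt\ge R^{1/2}
\end{equation}
holds with probability at least $p_0$.
\end{thm}

We first deduce Theorem \ref{thm1} from this estimate.

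\medskip
\noindent{\bf Proof of Theorem \ref{thm1}.}\ \
We may assume $R_0>1$. Put $h(R)=(\log R)^2/R$ for $R\ge R_0$ and $h(R)=1$ otherwise, so that $h\le1$. Fix an integer $p\ge1$. By \eqref{ens} and It\^o's formula, every bounded stopping time $t_*$ satisfies
\begin{equation}\label{ito}
\begin{split}
\E\|\om(t_*)\|^{2p}&+2p\,\E\int_0^{t_*}\|\om\|^{2p-2}\ip{D\om}{\om}\,dt\\
&\le\|\om(0)\|^{2p}+C\,\E\int_0^{t_*}\|\om\|^{2p-2}dt.
\end{split}
\end{equation}
In particular $\E\|\om(t)\|^{2p}\le C(1+R)^{2p}$ for $t\le1$. We claim that
\begin{equation}\label{step}
\E\int_0^{h(R)}\|\om\|^{2p-1}dt\le C\,\E\int_0^{h(R)}\big(1+\|\om\|^{2p-2}\ip{D\om}{\om}\big)\,dt.
\end{equation}
This is clear for $R<R_0$. For $R\ge R_0$ the left side is at most $CR^{2p-2}(\log R)^2$, while the expectation on the right is at least $cR^{2p-3/2}$ by Theorem \ref{thm2}.

Let $t_0=0$ and $t_{k+1}=t_k+h(\|\om(t_k)\|)$. Since the paths are continuous, $t_k\to\infty$. Given $t$, let $t_*$ be the first $t_k\ge t$; then $t_*\le t+1$. By the strong Markov property we can sum \eqref{step} over the intervals with $t_k<t$. Together with \eqref{ito} this gives
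\[
\E\int_0^{t_*}\|\om\|^{2p-1}ds\le C(t+1)+C\|\om(0)\|^{2p}+C\,\E\int_0^{t_*}\|\om\|^{2p-2}ds.
\]
The last term is absorbed by Young's inequality, so
\begin{equation}\label{avg}
\limsup_{t\to\infty}\frac1t\int_0^t\E\|\om\|^{2p-1}ds\le C_p,
\end{equation}
with $C_p$ independent of $\om(0)$. By \eqref{ens} and \eqref{coer}, the time averages of $\E\|\om\|_1^2$ are bounded too. The Krylov--Bogoliubov theorem gives a stationary measure. Applying \eqref{avg} to truncations of $\|\om\|^{2p-1}$, we see that every stationary measure has all moments.

For uniqueness we use asymptotic coupling as in \cite{GMR}. Let $\pi,\pi'$ be ergodic stationary measures, and let $\Phi$ be a bounded Lipschitz function of finitely many modes. By the ergodic theorem we can choose $\om_0$ and $\om_0'$ from which the time averages of $\Phi$ and $\|\cdot\|^2$ converge almost surely to their means under $\pi$ and $\pi'$, respectively. Let $\om$ start from $\om_0$. Let $\om'$ start from $\om_0'$ and solve \eqref{sys} with the same noise and the additional force $\nu\la_nP_n(\om-\om')$, where $P_n$ projects onto the first $n$ modes. By Ladyzhenskaya's inequality, the difference $u$ of the two velocities satisfies
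\[
\frac{d}{dt}\|u\|^2\le\big(C+C\|\om\|^2-\nu\la_n\big)\|u\|^2,
\]
with $C$ independent of $n$. For large $n$, therefore, $u$ decays exponentially almost surely. The additional force is then almost surely square integrable on $[0,\infty)$. By Girsanov's theorem the law of $\om'$ is absolutely continuous with respect to that of the solution of \eqref{sys} from $\om_0'$. Comparing time averages gives $\int\Phi\,d\pi=\int\Phi\,d\pi'$. Hence $\pi=\pi'$, and uniqueness follows by ergodic decomposition.
\qed

\section{Energy method at large amplitude}

\noindent{\bf Proof of Theorem \ref{thm2}.}\ \
Suppose that the theorem is false. Then there is a sequence of initial data with $R\to\infty$ for which the probability of \eqref{diss} tends to $0$. All limits below are taken along this sequence. Put
\[
\ep=1/R,\qquad T=(\log R)^2,\qquad w(s)=\ep\,\om(\ep s).
\]
With a rescaled Wiener process, again denoted by $W$, we have
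\begin{equation}\label{res}
dw+B(w,w)\,ds+\ep Dw\,ds=\ep^{3/2}\sigma\,dW,\qquad\|w(0)\|=1.
\end{equation}
Passing to a subsequence, we assume that $Pw(0)\to U\in H_0$. The identity \eqref{ens} becomes
\[
\|w(s)\|^2+2\ep\int_0^s\ip{Dw}{w}\,ds'=1+\ep^3s\sum_j\sigma_j^2+2\ep^{3/2}\int_0^s\ip{w}{\sigma\,dW}.
\]
By Doob's inequality, with probability tending to $1$, both the last term and the norm of $\zeta(s):=\ep^{3/2}\sigma W(s)$ are bounded by $\ep$ on $[0,T]$. In that case $\|w\|\ge1/2$ for as long as $\int_0^s\ip{Dw}{w}\le\ep^{1/2}$. If \eqref{diss} also fails, this integral cannot reach $\ep^{1/2}$ by time $T$. Hence, with probability tending to $1$,
\begin{equation}\label{good}
\sup_{s\le T}\|\zeta\|\le\ep,\qquad
\sup_{s\le T}\big|\|w\|^2-1\big|\le2\ep,\qquad
\int_0^T\|Qw\|_1^2\,ds\le C\ep^{1/2}.
\end{equation}

\smallskip
\noindent\emph{Step 1: the cross terms.}
We work on the event \eqref{good}. For each trigonometric polynomial $\chi$,
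\begin{equation}\label{weak}
|\ip{B(f,g)}{\chi}|=|\ip{B(f,\chi)}{g}|\le C_\chi\|f\|\,\|g\|.
\end{equation}
Let $Q_1$ be the projection onto a finite set of damped modes whose span contains the range of $f_0$. Put
\[
v=P(w-\zeta),\qquad g_{-1}=Q_1(w-\zeta),\qquad g_j=f_j(v)\quad(j\ge0),
\]
and $\rho=\|Qw\|+\ep$. Then $\|w-v\|\le\rho$, and \eqref{res} and \eqref{weak} give
\begin{equation}\label{chain}
\frac{dv}{ds}=F(v)+O(\rho),\qquad \frac{dg_j}{ds}=g_{j+1}+O(\rho)\quad(-1\le j\le r).
\end{equation}
In particular $g_{-1},\dots,g_r$ are uniformly bounded and uniformly Lipschitz. The compensating functions $K_j=\ip{g_{j-1}}{g_j}$ satisfy
\begin{equation}\label{K}
\frac{dK_j}{ds}=\|g_j\|^2+O\big(\rho+\|g_{j-1}\|\big)\qquad(0\le j\le r).
\end{equation}

Call a quantity \emph{small} if it is bounded by $C\ep^c$ with deterministic $C,c>0$. Multiplication by $T$ preserves smallness. By \eqref{good}, $\int_0^T\rho$ and $\int_0^T\|g_{-1}\|$ are small. Suppose that $\int_0^T\|g_{j-1}\|$ is small. The Lipschitz bound shows that $\sup\|g_{j-1}\|$ is small, and hence so is $\sup|K_j|$. Integrating \eqref{K}, we find that $\int_0^T\|g_j\|^2$ is small, and then so is $\int_0^T\|g_j\|$. By induction, $\sup\|g_j\|$ is small for every $j\le r$.

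By the condition (R), $F$ vanishes on the common zeros of $f_0,\dots,f_r$. The \L ojasiewicz inequality therefore gives an exponent $N$ such that
\[
\|F(v)\|^N\le C\sum_{j=0}^r\|f_j(v)\|\qquad\text{for }\|v\|\le2.
\]
Thus $\sup\|F(v)\|$ is small, and by \eqref{chain} so is $\sup\|v(s)-v(0)\|$.

The event \eqref{good} is nonempty for small $\ep$. It follows that $f_j(U)=0$ for $j\le r$, that is, $U\in M$. Also $\|U\|=1$, because $\|Qw\|$ is small at some time. We have shown that there are deterministic numbers $\eta\to0$ such that, with probability tending to $1$,
\begin{equation}\label{trap}
\sup_{s\le T}\|w\|\le2,\qquad\sup_{s\le T}\|Pw-U\|\le\eta,\qquad
\int_0^T\|Qw\|_1^2\,ds\le C\ep^{1/2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the matrix $S$.}
Take $S$, $a$ and $c_0$ from the condition (S) at $U$. Let $e$ be an eigenvector of $S$ with eigenvalue greater than $1$; it is a trigonometric polynomial. Let $w'$ solve \eqref{res} with the same initial datum and with $W$ replaced by
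\[
W(s)+\ep^{-1/2}\min(s,\ep)\,\sigma^{-1}e.
\]
The Cameron--Martin norm of this shift is $\|\sigma^{-1}e\|$, which does not depend on $\ep$. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality, $w'$ also satisfies \eqref{trap} with probability tending to $1$. Fix a sample for which both $w$ and $w'$ satisfy \eqref{trap}.

Put $\delta=\ep^{-2}(w'-w)$ and $\bar w=(w+w')/2$. Then $\bar w$ satisfies \eqref{trap}, and
\begin{equation}\label{delta}
\partial_s\delta=\mathcal L\delta+\ep^{-1}{\bf 1}_{[0,\ep]}\,e,\qquad\delta(0)=0,
\end{equation}
where $\mathcal Lf=-B(\bar w,f)-B(f,\bar w)-\ep Df$.

We compare $\mathcal L$ with $L_U$. The transport term does not contribute to $\ip{\mathcal Lf}{f}$. The embedding $H^{5/4}\subset L^\infty$, applied to the velocity of $f$, gives
\begin{align*}
|\ip{B(f,Q\bar w)}{f}|&\le C\|Q\bar w\|_1\|f\|^{7/4}\|f\|_1^{1/4}\\
&\le\ep\nu\|f\|_1^2+C\ep^{-1/7}\|Q\bar w\|_1^{8/7}\|f\|^2.
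\end{align*}
Using this with \eqref{coer}, and using \eqref{weak} for the finite matrix $S$, we obtain
\begin{equation}\label{cmp}
\begin{split}
\ip{\mathcal Lf}{f}&\le\ip{L_Uf}{f}+\big(C(\eta+\ep)+\gamma(s)\big)\|f\|^2,\\
\ip{\mathcal Lf}{Sf}&\ge\ip{L_Uf}{Sf}-\big(C(\eta+\ep)+\gamma(s)\big)\|f\|^2,
\end{split}
\end{equation}
where $\gamma=C\ep^{-1/7}\|Q\bar w\|_1^{8/7}+C\|Q\bar w\|$. By H\"older's inequality,
\[
\int_0^T\gamma\,ds\le C\ep^{1/7}T^{3/7}+C\ep^{1/4}T^{1/2}\to0.
\]
Note also that $|\ip{L_Uf}{f}|\le C\|f\|^2$.

On $[0,\ep]$ the function $\delta_1=\delta-(s/\ep)e$ solves $\partial_s\delta_1=\mathcal L\delta_1+(s/\ep)\mathcal Le$ with zero datum, and $\|\mathcal Le\|\le C(1+\|Q\bar w\|_1)$. The first inequality in \eqref{cmp} and Gronwall's lemma give $\|\delta(\ep)-e\|\to0$.

On $[\ep,T]$ we use the compensated energy
\[
\mathcal E(s)=\ip{S\delta}{\delta}-b(s)\|\delta\|^2,\qquad b(s)=1-4\int_0^s\gamma\,ds'.
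\]
Here $b\le1$ and $b\to1$ uniformly. The derivative of $b$ absorbs both terms containing $\gamma$ in \eqref{cmp}. Hence, by \eqref{S},
\[
\frac{d\mathcal E}{ds}\ge2\ip{(S-I)\delta}{L_U\delta}-o(1)\|\delta\|^2
\ge2a\mathcal E+(2c_0-o(1))\|\delta\|^2\ge2a\mathcal E.
\]
Since $\mathcal E(\ep)\to\ip{(S-I)e}{e}>0$, we conclude that
\[
c\exp(2aT)\le\mathcal E(T)\le C\|\delta(T)\|^2\le CR^4.
\]
This is impossible for large $R$, because $T=(\log R)^2$. Theorem \ref{thm2} is proved.
\qed

\section{Relation between the structural conditions}

The first statement below is the theorem of Elgindi, Hu and \v Sver\'ak \cite{EHS}. We include a version of their convex hull argument, since we need it for every flat torus.

\begin{thm}[Rank condition]\label{thmR}
Let $v(s)\in H_0$ solve $dv/ds+B(v,v)=0$ on an interval. Then the frequencies of $v$ lie on a line through the origin or on a circle centered at the origin, and $B(v,v)=0$. Consequently the condition {\rm(R)} holds.
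\end{thm}

\begin{proof}
The solution is analytic in $s$. Let $\mathcal K=-\mathcal K$ be the set of frequencies whose coefficients do not vanish identically, and fix a time at which none of them vanishes. The frequencies of $B(v,v)=-dv/ds$ lie in $\mathcal K$. Assume that $\mathcal K$ is not contained in a line, so that its convex hull is a polygon with $0$ in its interior. Put $\psi=\Delta^{-1}v$.

Given an edge, choose orthonormal coordinates in which it lies on $k_1=h>0$. Let $e^{ihx_1}f(x_2)$ and $e^{ihx_1}g(x_2)$ be the parts of $\psi$ and $v$ with frequencies on this edge. The part of $\{\psi,v\}$ with $k_1=2h$ vanishes, so $fg'-f'g=0$. Thus $g$ is a constant multiple of $f$, and all frequencies on the edge have the same length. Hence each edge carries only its two endpoints, and all vertices lie on one circle $|k|^2=\Lambda$.

Now $B(v,v)=\{\psi,v+\Lambda\psi\}$, and the frequencies of $v+\Lambda\psi$ are interior to the polygon. Suppose $v+\Lambda\psi\ne0$. Let $\beta\in(0,1)$ be the least number such that the polygon dilated by $\beta$ contains these frequencies. For a suitable edge, $v+\Lambda\psi$ has a nonzero part $e^{i\beta hx_1}\tilde g(x_2)$. The part of $B(v,v)$ with $k_1=(1+\beta)h$ vanishes, so $\tilde g'/\tilde g=\beta f'/f$. The function $f$ is a sum of two exponentials and has a simple complex zero. There the logarithmic derivative of the entire function $\tilde g$ has residue $\beta\notin\Z$, which is impossible. Thus $\mathcal K$ lies on the circle. For a line as well as for a circle we have $B(v,v)=0$.

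Finally, all $f_j$ vanish on $M$. Conversely, if $f_j(v_0)=0$ for all $j$, then $f_0$ vanishes along the analytic solution of $dv/ds=F(v)$ through $v_0$. This solution solves the Euler equation, so $v_0\in M$. By Hilbert's basis theorem, finitely many $f_j$ have the same common zeros as all of them.
\end{proof}

The next proof starts from the classical indefinite Lyapunov form of an exponential dichotomy \cite{DK}. What we need in addition is that it can be chosen to differ from $-\|f\|^2$ by a finite matrix.

\begin{thm}[Relation between (I) and (S)]\label{thmS}
The condition {\rm(I)} implies the condition {\rm(S)}.
\end{thm}

\begin{proof}
Write $L=L_U=A+A_1$. Here $A=-B(U,\cdot)$ generates the unitary group of composition with a smooth area-preserving flow, and $A_1=-B(\cdot,U)$ is compact. By Duhamel's formula, $e^{tL}-e^{tA}$ is compact and norm continuous in $t$. Hence the spectrum of $e^L$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity, and it is not empty by (I).

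Choose $a>0$ such that this spectrum misses the circle of radius $e^a$ and meets its exterior. Let $\Pi_+\ne0$ be the finite rank spectral projection for the exterior, and let $\Pi_-=I-\Pi_+$. Define a bounded symmetric operator $S_0$ by
\[
\ip{(S_0-I)f}{f}=2a\int_{-\infty}^0\|e^{t(L-a)}\Pi_+f\|^2dt-2a\int_0^\infty\|e^{t(L-a)}\Pi_-f\|^2dt.
\]
Both integrals converge exponentially. The form is positive on the range of $\Pi_+$. Since $e^{tL}\Pi_-$ is unitary up to a compact operator and $2a\int_0^\infty e^{-2at}dt=1$, the operator $S_0$ is compact. So it has an eigenvalue greater than $1$. Differentiating along $e^{t(L-a)}f$, we get for $f$ in the domain of $A$
\begin{equation}\label{lyap}
\ip{(S_0-I)f}{(L-a)f}=a\big(\|\Pi_+f\|^2+\|\Pi_-f\|^2\big)\ge\frac a2\|f\|^2.
\end{equation}

The maps $S\mapsto e^{-tA}Se^{tA}$ form a strongly continuous group on the Banach space of compact symmetric operators. In \eqref{lyap} the terms $a\|f\|^2$ on the two sides of the equality cancel, which shows that the form $\ip{S_0f}{Af}$ is given by a compact operator. Thus $S_0$ belongs to the domain of the generator of this group.

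The symmetric finite rank operators with range in $C^\infty$ form a dense invariant subspace of this domain, and hence a core \cite[Proposition II.1.7]{EN}. Truncating Fourier series, we see that the finite symmetric matrices form a core as well. So for every $\eta>0$ there is such a matrix $S$ with
\[
\|S-S_0\|\le\eta,\qquad|\ip{(S-S_0)f}{Af}|\le\eta\|f\|^2.
\]
For small $\eta$ it has an eigenvalue greater than $1$ and satisfies \eqref{S} with $c_0=a/4$.
\end{proof}

\section{Application to the rectangle}

The steady flows that concern us here are the cellular flows. Their instability for square cells was studied numerically in \cite{Th}. We need a proof that covers every shape of the cells and respects the walls.

\begin{thm}[Instability of cellular flows]\label{cell}
For every rectangle there is $\Lambda_0$ such that $L_U$ has an eigenvalue with positive real part whenever $U$ is a nonzero multiple of some $e_j$ with $\la_j>\Lambda_0$.
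\end{thm}

Let $U$ be a multiple of $\sin k_1x_1\sin k_2x_2$, where $k_1=m/l_1$ and $k_2=n/l_2$. We may assume $k_1\ge k_2$. Put
\[
X=k_1x_1-\frac\pi2,\quad Y=k_2x_2-\frac\pi2,\quad
\theta=\frac{k_2^2}{k_1^2+k_2^2}\le\frac12,\quad\tau=1-\theta.
\]
Then $L_U$ is a nonzero real multiple of $J(I-G)$. Here $J=\{\psi,\cdot\}$ in the variables $(X,Y)$, with $\psi=\cos X\cos Y$, and $G$ is the Fourier multiplier $1/\mu$ with
\[
\mu(p,q)=\tau p^2+\theta q^2.
\]

For $\kappa\in\R^2$ let $V_\kappa$ be the space of square summable series in $e^{i(pX+qY)}$ with $(p,q)\in\kappa+2\Z^2$. Restriction to the cell $\mathcal C=(-\pi/2,\pi/2)^2$ identifies $V_\kappa$ with $L^2(\mathcal C)$, the measure being normalized. We work in
\[
E_\kappa=V_\kappa\oplus V_{\kappa+(1,1)},
\]
and only with $\kappa$ for which this space does not contain the frequency $0$. On $E_\kappa$ the operator $G$ is compact, while $J$ is skew-adjoint and exchanges the two summands. The operator $\Sigma=I\oplus(-I)$ therefore conjugates $J(I-G)$ to its negative, so the sign of $U$ plays no role.

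Let $\Pi$ be the orthogonal projection onto $\Ker J$. It is the time average over the closed level curves of $\psi$ in each cell, and it preserves both summands. On either summand it fixes the functions whose restriction to $\mathcal C$ is a function of $\psi$. It annihilates those whose restriction is odd in $Y$, or odd in $(X,Y)$. Define
\[
\mathfrak a(\phi)=\ip{(\mu-1)\phi}{\phi}+\|\Pi\phi\|^2.
\]
For a subspace $Z$, let $\ind Z$ be the largest dimension of a subspace of $Z$ on which $\mathfrak a$ is negative definite. Let $\ind_0Z$ be the largest dimension of a subspace on which $\mathfrak a\le0$.

Part (i) of the following lemma is the parity criterion of Lin \cite{Lin}. Part (ii) is a criterion of the type due to Grillakis \cite{Gr}.

\begin{lem}\label{crit}
Let $Z\subset E_\kappa$ be a closed subspace invariant under $G$ and $e^{tJ}$. Then $J(I-G)$ has a positive eigenvalue on $Z$ in each of the following cases.

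{\rm(i)} $Z$ is invariant under complex conjugation, and $\ind Z=\ind_0Z$ is odd.

{\rm(ii)} $Z=Z_1\oplus Z_2$ with $Z_1\subset V_\kappa$ and $Z_2\subset V_{\kappa+(1,1)}$, and $\ind Z_1>\ind_0Z_2$.
\end{lem}

\begin{proof}
For $z>0$ define on $Z$
\[
T_z=I-G^{1/2}\big(I-z(z-J)^{-1}\big)G^{1/2}.
\]
If $T_z\chi=0$ with $\chi\ne0$, put $f=(I-z(z-J)^{-1})G^{1/2}\chi$. Then $Gf=G^{1/2}\chi\ne0$ and $J(I-G)f=zf$. Suppose, then, that every $T_z$ is invertible.

The operator $z(z-J)^{-1}$ tends strongly to $\Pi$ as $z\to0$, and to $I$ as $z\to\infty$. Hence $I-T_z$ extends to a norm continuous family of compact operators on $[0,\infty]$, with
\[
T_\infty=I,\qquad\ip{T_0\chi}{\chi}=\mathfrak a(G^{1/2}\chi).
\]
Take finite rank orthogonal projections $P_N\to I$. On any compact subinterval of $[0,\infty]$ where $T_z$ is invertible, its compression to the range of $P_N$ is invertible for all large $N$.

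In case (i), $T_0$ is invertible too. Choose the $P_N$ real. The determinant of the compression is then real and nonzero on $[0,\infty]$. For large $N$ it is negative at $0$, and it equals $1$ at $\infty$. This is a contradiction.

In case (ii), $\Sigma T_z$ is self-adjoint, since $\Sigma J=-J\Sigma$. Let $N_1$ be the negative spectral subspace of $T_0$ in $Z_1$, and $N_2$ its positive spectral subspace in $Z_2$. Then $\Sigma T_0\le-c$ on $N_1\oplus N_2$, so $\Sigma T_{z_0}$ is negative definite there for some $z_0>0$. Choose $P_N$ commuting with $\Sigma$, with range containing $N_1$. The compression of $\Sigma T_{z_0}$ has at least
\[
\ind Z_1+\dim P_NZ_2-\ind_0Z_2
\]
negative eigenvalues, whereas that of $\Sigma T_\infty$ has $\dim P_NZ_2$. The number of negative eigenvalues cannot change on $[z_0,\infty]$, so we again have a contradiction.
\end{proof}

\begin{lem}\label{upper}
Let $Z\subset V_\kappa$ be a closed subspace invariant under $G$, on which $\mu-1$ is invertible and has exactly $N$ negative eigenvalues. Suppose that $f\in Z\cap\Ker J$ satisfies
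\[
\mathfrak b(f):=\ip{\mu(\mu-1)^{-1}f}{f}<0.
\]
Then $\ind_0Z\le N-1$.
\end{lem}

\begin{proof}
Let $\|f\|=1$ and $g=(\mu-1)^{-1}f$. Then $\beta:=\ip{g}{f}<-1$. Write $\phi=\phi'+tg$ with $\phi'\perp f$. This decomposition is orthogonal for the form of $\mu-1$, which is negative on $g$. So on $f^\perp$ that form is nondegenerate with $N-1$ negative directions. Moreover
\[
\mathfrak a(\phi)\ge\ip{(\mu-1)\phi}{\phi}+|\ip{\phi}{f}|^2
=\ip{(\mu-1)\phi'}{\phi'}+|t|^2(\beta+\beta^2),
\]
and $\beta+\beta^2>0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{cell}.}\ \
We first find, for each $\theta$, a space $E_\kappa$ on which $J(I-G)$ has a positive eigenvalue.

\smallskip
\noindent\emph{Case 1: $1/4\le\theta\le1/2$.}
Take $\kappa=(1/2,1/2)$, so that $V_{\kappa+(1,1)}=V_{-\kappa}$. Let $Z$ consist of the functions in $E_\kappa$ that are even in $(X,Y)$. It is invariant under $G$, $e^{tJ}$ and conjugation. Symmetrization identifies $V_\kappa$ with $Z$ and preserves $\mathfrak a$ up to a positive factor. By Lemma \ref{crit}\,(i), it suffices to show that $\ind V_\kappa\ge1$ and $\ind_0V_\kappa\le1$.

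For $\phi=e^{i(X+Y)/2}$, the number $\|\Pi\phi\|^2$ is at most the mean of $\cos^2((X+Y)/2)$ over $\mathcal C$. Hence
\[
\mathfrak a(\phi)\le-\frac34+\frac12+\frac2{\pi^2}<0,
\]
and $\ind V_\kappa\ge1$.

Label the modes of $V_\kappa$ by the pairs of positive odd integers $(i,j)=(2|p|,2|q|)$. Each pair occurs once. At $(1,1)$, $(1,3)$, $(3,1)$, $(3,3)$ the values of $\mu$ are
\[
\frac14,\qquad\frac{1+8\theta}4,\qquad\frac{9-8\theta}4,\qquad\frac94,
\]
and $\mu\ge7/4$ at all other modes. If $\theta\ge3/8$, then $\mathfrak a$ is positive definite on the orthogonal complement of the mode $(1,1)$. For $\theta=3/8$ we use here that the mode $(1,3)$ has nonzero mean on $\mathcal C$, so that $\Pi$ does not annihilate it.

If $\theta<3/8$, we apply Lemma \ref{upper} with $N=2$ and $f=\psi$ on $\mathcal C$. The squared coefficients of $f$ are proportional to $w_iw_j$, where $w_i=(i^2-4)^{-2}$. By Parseval's identity $\sum w_i=\pi^2/64$. The modes other than the four listed above have total weight $(\pi^2/64)^2-(34/225)^2<10^{-3}$. The values of $\mu/(\mu-1)$ at $(1,3)$ and $(3,1)$ add up to
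\[
2-\frac8{(3-8\theta)(5-8\theta)}\le-\frac23.
\]
Thus, up to a positive factor,
\[
\mathfrak b(f)\le-\frac13\cdot\frac1{81}-\frac23\cdot\frac1{225}+\frac95\cdot\frac1{625}+\frac73\cdot10^{-3}<0.
\]

\smallskip
\noindent\emph{Case 2: $1/7\le\theta<1/4$.}
Take $\kappa=(t,0)$ with $t>0$ small, and the closed spans
\begin{equation}\label{row}
\begin{split}
Z_1&={\rm span}\{e^{ipX}\sin qY\,;\ p\in t+2\Z,\ q=2,4,\dots\},\\
Z_2&={\rm span}\{e^{ipX}\cos qY\,;\ p\in t+1+2\Z,\ q=1,3,\dots\}.
\end{split}
\end{equation}
Their sum consists of the functions in $E_\kappa$ that are odd about the lines $Y=\pm\pi/2$, so it is invariant. On $Z_1$ we have $\Pi=0$, and $\mu(t,2)<1$ for small $t$. Hence $\ind Z_1\ge1$.

On $Z_2$ we have $\mu>1$ except at the mode $(t-1,1)$, where $\mu<1$. By Lemmas \ref{upper} and \ref{crit}\,(ii), it suffices to find $f\in Z_2\cap\Ker J$ with $\mathfrak b(f)<0$. Put $\xi=7/16$. Let $f$ be the combination of $\psi$ and $1$ on $\mathcal C$ whose Fourier transform over $\mathcal C$ is
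\begin{gather*}
\hat f(p,q)=(1-\xi)\alpha(p)\alpha(q)+\xi\beta(p)\beta(q),\\
\alpha(p)=\frac{4\cos(\pi p/2)}{\pi(1-p^2)},\qquad\beta(p)=\frac{\sin(\pi p/2)}p.
\end{gather*}
Up to a positive constant, $\mathfrak b(f)$ is the sum of $\hat f^2\mu/(\mu-1)$ over the modes of $Z_2$. We compute its limit as $t\to0$.

We have $\alpha(1)=\beta(1)=1$, $\alpha'(1)=-1/2$ and $\beta'(1)=-1$. So the even function $h(p)=\hat f(p,1)^2$ satisfies $h(1)=1$ and $h'(1)=-1-\xi$. The two modes $(t\pm1,1)$ contribute
\[
h(1+t)+h(1-t)+\frac1{\tau t}\Big(\frac{h(1+t)}{2+t}-\frac{h(1-t)}{2-t}\Big)
\longrightarrow2-\frac{3/2+\xi}{\tau}.
\]
Since $\alpha$ vanishes at the odd integers other than $\pm1$, the sum over the remaining modes tends to $2\xi^2s_\theta$ by dominated convergence. Here
\[
s_\theta=\sum\frac1{p^2q^2}\Big(1+\frac1{\tau(p^2-1)+\theta(q^2-1)}\Big),
\]
summed over the positive odd pairs $(p,q)\ne(1,1)$. Separating the cases $p=1$, $q=1$ and $p,q\ge3$ in the second term, we get
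\[
s_\theta\le\Big(\frac{\pi^4}{64}-1\Big)+\Big(\frac54-\frac{\pi^2}8\Big)\Big(\frac1\theta+\frac1\tau\Big)+\frac18\Big(\frac{\pi^2}8-1\Big)^2.
\]
As $1/\theta+1/\tau\le49/6$, the right side is less than $0.523+0.134+0.007<2/3$. As $1/\tau\ge7/6$, the limit of the whole sum is less than
\[
2-\frac{31}{16}\cdot\frac76+\frac43\cdot\frac{49}{256}=-\frac1{192}.
\]
Thus $\mathfrak b(f)<0$ for small $t$.

\smallskip
\noindent\emph{Case 3: $0<\theta\le1/7$.}
Take $\kappa=(0,1)$. Let $Z_1$ be spanned by $\cos pX\cos qY$ with $p$ even and $q$ odd, and $Z_2$ by $\sin pX\sin qY$ with $p$ odd and $q\ge2$ even. Their sum consists of the functions in $E_\kappa$ that are even about $X=\pi/2$ and odd about $Y=\pi/2$, so it is invariant. On $Z_2$ we have $\mu>1$, and hence $\ind_0Z_2=0$. The function
\[
g=4J(\sin X\sin2Y)=-\cos Y-3\cos3Y+\cos2X\,(3\cos Y+\cos3Y)
\]
belongs to $Z_1$ and is orthogonal to $\Ker J$. For $\phi=Gg$ we thus have $\|\phi-\Pi\phi\|^2\ge2\ip{\phi}{g}-\|g\|^2$, and so
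\[
\mathfrak a(\phi)\le\|g\|^2-\ip{Gg}{g}\le\frac{15}2-\frac1\theta-\frac9{16}<0.
\]
Lemma \ref{crit}\,(ii) applies.

\smallskip
\noindent\emph{Case 4: $0<\theta\le10^{-3}$.}
For these $\theta$ we need an interval of $\kappa$ that does not depend on $\theta$. Use \eqref{row} with any $t\in[1/8,1/4]$. In $Z_1$ we have $\mu(t,q)<1$ whenever $\theta q^2<15/16$. In $Z_2$ the inequality $\mu\le1$ forces $p=t-1$ and $\theta q^2<1/2$. Therefore
\[
\ind Z_1\ge\frac12\sqrt{\frac{15}{16\theta}}-1>\frac12\sqrt{\frac1{2\theta}}+\frac12\ge\ind_0Z_2,
\]
and Lemma \ref{crit}\,(ii) applies again.

\smallskip
\noindent\emph{Return to the rectangle.}
The space $H$ consists of the functions with periods $2\pi m$ in $X$ and $2\pi n$ in $Y$ that are odd about $X=-\pi/2$ and $Y=-\pi/2$. The reflections in these two lines commute with $J$ and $G$. Large $\la_j$ implies large $m$, and also large $n$ if $\theta\ge10^{-3}$.

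If $\theta\le10^{-3}$ and $m\ge8$, choose $t\in m^{-1}\Z$ in Case 4. The eigenfunction has the required periods and is odd about $Y=-\pi/2$. It has no frequency in common with its reflection in $X=-\pi/2$, because $2t\notin\Z$. So its odd part is a nonzero eigenfunction in the complexification of $H$.

Let now $\theta\in[10^{-3},1/2]$. After conjugation by $e^{i\kappa\cdot(X,Y)}$, the operator $J(I-G)$ on $E_\kappa$ is a fixed operator plus a bounded one that is norm continuous in $(\theta,\kappa)$. Since $JG$ is compact, its spectrum in the open right half-plane consists of isolated eigenvalues, and these persist under small changes of $(\theta,\kappa)$. By Cases 1--3 and compactness, there is $\eta>0$ such that for each of these $\theta$ the unstable $\kappa$ include a disc of radius $\eta$. For large $m$ and $n$ this disc contains a point $\kappa\in m^{-1}\Z\times n^{-1}\Z$ with $2\kappa_1,2\kappa_2\notin\Z$. The eigenfunction and its three reflections have disjoint sets of frequencies. Its part that is odd about both lines is therefore a nonzero eigenfunction in the complexification of $H$.
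\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}\ \
The frequencies of a nonzero function that is odd in both variables do not lie on a line. Since $l_1^2/l_2^2$ is irrational, the eigenvalues $\la_j$ are simple. By Theorem \ref{thmR}, every $U\in M\setminus\{0\}$ is thus a multiple of one undamped $e_j$. Theorem \ref{cell} gives the condition (I), and Remark \ref{rem} applies.
\qed

\medskip
We now identify the fluxes. Let $P_{\le\Lambda}$ project onto the modes with $\la_j\le\Lambda$. In the stationary state, the mean fluxes of enstrophy and energy out of these modes are
\begin{align*}
\mathcal F_Z(\Lambda)&=\E\ip{B(\om,\om)}{P_{\le\Lambda}\om},\\
\mathcal F_E(\Lambda)&=\E\ip{B(\om,\om)}{(-\Delta)^{-1}P_{\le\Lambda}\om}.
\end{align*}
The injection rates are $I_Z=\frac12\sum\sigma_j^2$ and $I_E=\frac12\sum\sigma_j^2/\la_j$, and $\Lambda_f=I_Z/I_E$ is the squared forcing wave number.

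\begin{cor}[Dual cascade]\label{flux}
In Theorem \ref{main}, suppose that $d_j=0$ for $\Lambda_-<\la_j<\Lambda_+$. Then for $\Lambda_-\le\Lambda<\Lambda_+$,
\[
\mathcal F_Z(\Lambda)=\frac12\sum_{\la_j\le\Lambda}\sigma_j^2-r_Z,\qquad
\mathcal F_E(\Lambda)=-\frac12\sum_{\la_j>\Lambda}\frac{\sigma_j^2}{\la_j}+r_E,
\]
where $r_Z$ and $r_E$ do not depend on $\Lambda$ and
\[
0\le r_Z\le\frac{\Lambda_-}{\Lambda_f}I_Z,\qquad0\le r_E\le\frac{\Lambda_f}{\Lambda_+}I_E.
\]
\end{cor}

\begin{proof}
This is Fj\o rtoft's argument \cite{Fj}, which the moment bounds justify. Put $m_j=d_j\E\ip{\om}{e_j}^2$. It\^o's formula for $\ip{\om}{e_j}^2$ gives
\[
\E\big[\ip{B(\om,\om)}{e_j}\ip{\om}{e_j}\big]=\sigma_j^2/2-m_j.
\]
The balances of enstrophy and energy give $\sum m_j=I_Z$ and $\sum m_j/\la_j=I_E$. The formulas follow with
\[
r_Z=\sum_{\la_j\le\Lambda_-}m_j\le\Lambda_-I_E,\qquad
r_E=\sum_{\la_j\ge\Lambda_+}\frac{m_j}{\la_j}\le\frac{I_Z}{\Lambda_+}.\qedhere
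\]
\end{proof}

For instance, let $\Lambda_-\ll\Lambda_f\ll\Lambda_+$, and take $\sigma_j$ very small outside a band around $\Lambda_f$. Up to an arbitrarily small relative error, $\mathcal F_Z=I_Z$ throughout the undamped range above the band, and $\mathcal F_E=-I_E$ throughout the undamped range below it. We make no claim about the energy spectrum, or about bounds uniform in $\Lambda_+$.

The two balances also show that some large scale has to be damped. If every damped mode has $\la_j>\Lambda_f$, they are incompatible, and there is no stationary measure with finite mean enstrophy.

\section{Application to the torus}

On a torus the set $M$ contains shear flows with arbitrary trigonometric profiles. Let $\Gamma$ be the lattice of frequencies, and let $\mathcal K\subset\Gamma$ be the set of frequencies of the undamped modes.

\begin{thm}[Stationary measure on the torus]\label{torus}
For every flat torus there is $N_0$ with the following property. Assume {\rm(A)}, and assume that

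{\rm(i)} $\mathcal K$ contains no two non-parallel vectors of equal length;

{\rm(ii)} no vector of $\mathcal K$ is parallel to a nonzero vector of $\Gamma$ of length at most $N_0$.

\noindent Then the conclusion of Theorem \ref{thm1} holds.
\end{thm}

For almost every lattice (i) is automatic. The damping can then be removed from any finite set of frequencies outside finitely many fixed lines.

\begin{proof}
We verify (I) by a long-wave argument (cf.\ \cite{BFY}), which must be uniform in the profile. By Theorem \ref{thmR} and (i), the frequencies of $U\in M\setminus\{0\}$ lie in $\Z k_0$ for a primitive $k_0\in\Gamma$. By (ii), $|k_0|>N_0$. In orthonormal coordinates $(x,y)$ with $y$ along $k_0$, the velocity is $(V(y),0)$, where $V$ has period $\ell=2\pi/|k_0|$. Write $[\,\cdot\,]$ for the mean over a period. Then $[V]=0$, and we may normalize $[V^2]=1$.

Let $(\alpha,\beta)\in\Gamma$ with $\alpha>0$, and put $\varrho=(V-z)^2$ for $|z-i|\le1/2$. By Rayleigh's equation, the stream function $e^{i\alpha x}(V-z)\phi(y)$ gives an eigenfunction of $L_U$ with eigenvalue $-i\alpha z$ if $\phi\ne0$ and
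\[
(\varrho\phi')'=\alpha^2\varrho\phi,\qquad\phi(y+\ell)=e^{i\beta\ell}\phi(y).
\]
This eigenvalue has positive real part. Such a $\phi$ exists exactly when the monodromy matrix of the system $\phi'=\alpha\chi/\varrho$, $\chi'=\alpha\varrho\phi$ has trace $2\cos\beta\ell$.

We have $[|\varrho|]\le4$ and $|1/\varrho|\le4$. For $\alpha\ell\le1$, the series of iterated integrals shows that the trace equals
\[
2+\alpha^2\ell^2[\varrho]\,[1/\varrho]+O(\alpha^4\ell^4),
\]
with an absolute constant. Since $[\varrho]=1+z^2$, the eigenvalue equation is an analytic equation in $z$ of the form
\begin{equation}\label{disp}
(1+z^2)\,[(V-z)^{-2}]+O\big(\alpha^2\ell^2+\beta^2/\alpha^2\big)=0.
\end{equation}

We claim that there is an absolute constant $\eta>0$ such that \eqref{disp} has a root in the disc whenever $\alpha\ell\le\eta$ and $|\beta|\le\eta\alpha$. If not, take a sequence of counterexamples with $\eta\to0$. The distributions of the values of $V$ have variance $1$, so a subsequence converges weakly to a probability measure $\pi$. The left side of \eqref{disp} then converges uniformly on the disc to $(1+z^2)\int(v-z)^{-2}d\pi(v)$. This function vanishes at $z=i$. It is not identically zero, since it is analytic in the upper half-plane and tends to $1$ as $z\to i\infty$. Hurwitz's theorem gives a contradiction.

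Finally, choose a finite subset of $\Gamma$ whose directions are so dense that, for every direction of $k_0$, one of its vectors has $\alpha>0$ and $|\beta|\le\eta\alpha$. If $N_0$ is large, this vector also satisfies $\alpha\ell\le\eta$. Hence (I) holds, and Remark \ref{rem} applies.
\end{proof}

\begin{remark}
We have not treated a full undamped annulus on the square torus. By Theorems \ref{thm1}, \ref{thmR} and \ref{thmS}, it would suffice to prove the linear instability of all Laplace eigenfunctions and all shear flows with frequencies in the annulus. Nor have we treated noise that vanishes exactly outside a band.
\end{remark}

\end{document}
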